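\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bt}{\,\bar{\otimes}\,}

\begin{document}

\begin{center}
{\large\bf NON-MICROSTATES FREE ENTROPY DIMENSION\\ AND INDECOMPOSABILITY OF II$_1$ FACTORS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

The purpose of this paper is to show that Voiculescu's non-microstates free entropy $\chi^*$ obstructs Cartan subalgebras, tensor product decompositions and property $\Gamma$.

For the microstates free entropy $\chi$ these are classical applications. Every generating tuple of a II$_1$ factor has free entropy dimension $\delta_0\le1$ if the factor has a Cartan subalgebra or property $\Gamma$ \cite{V3}, is not prime \cite{Ge}, or has property $T$ \cite{JS}. The hyperfinite case is computed in \cite{Ju}. Since $\chi^*$ was introduced in \cite{V5}, it has been a problem to obtain the same conclusions from it. The inequality $\chi\le\chi^*$ of \cite{BCG} goes the wrong way for this, and the two entropies can differ (see \cite{Je} and its references).

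The known results in this direction assume much more than finite entropy. Dabrowski \cite{Da} proved that finite free Fisher information $\Phi^*$ excludes property $\Gamma$, and that finite entropy gives a factor. Dabrowski and Ioana \cite{DI} proved primeness under hypotheses that include $\Phi^*<\infty$, and absence of Cartan subalgebras under further restrictions, such as polynomial conjugate variables. Diez \cite{Di} obtains strong solidity from a convexity assumption. As far as we know, absence of Cartan subalgebras was open under the sole hypothesis $\Phi^*<\infty$, and even non-amenability was open under the hypothesis $\chi^*>-\infty$.

We prove the following (Theorem \ref{main}). Suppose that a II$_1$ factor has a diffuse regular amenable subalgebra (a Cartan subalgebra, for instance), or has property $\Gamma$, or is not prime, or has property $T$. Then \emph{every} self-adjoint generating tuple has non-microstates free entropy dimensions
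\[
\delta^*(X_1,\dots,X_n)=\delta^\star(X_1,\dots,X_n)=1 .
\]
In particular, if $n\ge2$ and $\chi^*(X_1,\dots,X_n)>-\infty$, then $W^*(X_1,\dots,X_n)$ is a prime II$_1$ factor with no Cartan subalgebra and without property $\Gamma$. No approximation property or embeddability is assumed.

Our starting point is the inequality $\delta^\star\le\Delta$ of Connes and Shlyakhtenko \cite{CS}. They consider Hochschild $1$-cycles, that is, tuples of operators with
\[
\textstyle\sum_i[X_i,T_i]=0 .
\]
By pairing cycles of finite rank with a dual system of the perturbed tuple $Y=X+\sqrt t\,S$, they show that each unit of Murray--von Neumann dimension of such cycles contributes $1/t$ to $\Phi^*(Y)$. This bound is sharp for generators of group algebras \cite{MS}. But cycles of finite rank only record algebraic relations among the generators. The space of all Hilbert--Schmidt cycles, on the other hand, has dimension $n-1$ whenever $M=W^*(X)$ is diffuse. We show that all of these cycles contribute as soon as $M$ is amenable, or is uniformly close to being contained in $W^*(Y)$ (Section 2).

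The main new step is a description of the inclusion $W^*(Y)\subset W^*(X,S)$, valid for an arbitrary tuple $X$ and all but countably many $t$ (Section 3). It comes from observing a second, very noisy copy $S'+\kappa X$ of $X$. Free noise lives in the coarse bimodule, so it hides nothing that is singular with respect to that bimodule. On the other hand, for most $t$ the extra information vanishes as $\kappa\to0$. Perturbation by vanishing side information is a familiar device in statistical inference (see e.g.\ \cite{Mo}), and the filtration we use is a free version of stochastic localization \cite{El}.

In Section 4 we combine this with arguments from deformation/rigidity theory. The spectral gap and mixing arguments are those of Popa \cite{Po2} and Peterson \cite{Pe}, and the use of weak compactness is that of Ozawa and Popa \cite{OP}. In \cite{OP} weak compactness comes from an approximation property. Here it comes from one side of a dichotomy, whose other side is handled by Theorem \ref{singular}.

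\subsection{Notation.}
Throughout, $X=(X_1,\dots,X_n)$ is a tuple of self-adjoint elements generating a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. The tuple $S=(S_1,\dots,S_n)$ is a standard free semicircular family, free from $M$. For $t>0$ we put
\[
N=W^*(X,S),\qquad Y=Y(t)=X+\sqrt t\,S,\qquad Q_t=W^*(Y(t)).
\]
The trace-preserving expectation onto a subalgebra $P$ is $E_P$, and $e_P$ is the projection onto $L^2(P)$. We abbreviate $E_{Q_t},e_{Q_t}$ to $E_t,e_t$, and write $x^\perp=x-E_t(x)$ when $t$ is understood. Since $p(Y(t))\to p(X)$ for every polynomial $p$,
\begin{equation}\label{pointwise}
\lim_{t\to0}\|x-E_t(x)\|_2=0,\qquad x\in M .
\end{equation}
Inner products of tuples are summed over the entries, and $\|\cdot\|_2$ is the associated norm. Left and right multiplications are denoted by $\lambda$ and $\rho$, and $P^o$ is the opposite algebra of $P$.

A $Q,P$-bimodule is \emph{coarse} if it embeds in a multiple of $L^2(Q)\bt L^2(P)$. Every bimodule has a largest coarse sub-bimodule, whose orthogonal complement we call its \emph{singular part}. The projection onto the singular part is central in the von Neumann algebra generated by the two actions.

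A subalgebra $P\subset M$ is \emph{regular} if its unitary normalizer $\mathcal N_M(P)$ generates $M$. We use two facts about amenability \cite{Co,EL}. A finite factor $P\subset B(H)$ is amenable if there is a $P$-central state on $B(H)$ extending its trace. If $P$ is amenable, a normal representation of $P^o$ and a commuting representation of a $C^*$-algebra $C$ combine to a representation of $C\otimes_{\min}P^o$.

\section{Fisher information and $L^2$-cycles.}

\subsection{Review of non-microstates entropy dimension.}
Let $\hat S_i=E_t(S_i)$ and $\varphi(t)=\|\hat S\|_2^2\le n$. By \cite{V5}, the conjugate variables of $Y(t)$ are $\hat S_i/\sqrt t$, the function
\[
\Phi^*(Y(t))=\varphi(t)/t
\]
is non-increasing, and
\[
\chi^*(X)=\frac12\int_0^\infty\Big(\frac n{1+t}-\frac{\varphi(t)}t\Big)dt+\frac n2\log2\pi e .
\]
The two dimensions are defined, as in \cite{CS}, by
\[
\delta^*(X)=n-\liminf_{t\to0}\frac{\chi^*(Y(t))}{\log\sqrt t},\qquad
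\delta^\star(X)=n-\liminf_{t\to0}\varphi(t).
\]
We have $\chi^*(Y(t))=\chi^*(Y(1))-\frac12\int_t^1\varphi(s)\,ds/s$. Hence the statement
\begin{equation}\label{goal}
\lim_{t\to0}\varphi(t)=n-1
\end{equation}
implies $\delta^*(X)=\delta^\star(X)=1$. For $n\ge2$ it also implies $\chi^*(X)=-\infty$.

\subsection{The dual system of $Y$.}
We compress creation operators to $L^2(Q_t)$, as in \cite{CS}. Identities (b) and (c) below are operator forms of computations in \cite{Da}. Let $p_1$ be the projection onto $\mathbb C1$.

\begin{lem}\label{dual}
There are bounded operators $d_1,\dots,d_n$ on $L^2(Q_t)$ such that:

(a) $d_i+d_i^*=\lambda(\hat S_i)$;

(b) $\sum_i[d_i,\lambda(Y_i)]=\sqrt t\,(n-1+p_1)$;

(c) $d_id_i^*=\lambda(g_i)$, where $g_i\in Q_t$ and $\tau(g_i)=\|\hat S_i\|_2^2$.

\noindent Moreover $\sum_i[Y_i,\hat S_i]=0$.
\end{lem}

\begin{proof}
Let $\ell_i$ be the creation operators of the Appendix, for $M\subset N$. They satisfy $\ell_i^*1=0$ and $[\ell_i^*,\rho(Y_j)]=\sqrt t\,\delta_{ij}p_1$. Therefore, for a monomial $w=Y_{j_1}\cdots Y_{j_k}$,
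\[
\ell_i^*w=\sqrt t\sum_{m:\,j_m=i}\tau(w_{<m})\,w_{>m},
\]
where $w_{<m}$ is the product of the letters before the $m$-th, and so on. Thus $\ell_i^*$ preserves $L^2(Q_t)$, and we let $d_i$ be its restriction. Compressing $\lambda(S_i)=\ell_i+\ell_i^*$ gives (a). Next,
\[
\frac1{\sqrt t}\sum_i[d_i,\lambda(Y_i)]w
=nw+\sum_{m=1}^k\big(\tau(w_{\le m})w_{>m}-\tau(w_{<m})w_{\ge m}\big)
=nw+\tau(w)-w,
\]
which is (b). Since $d_ip_1=0$, we have
\[
[d_id_i^*,\rho(Y_j)]=\sqrt t\,\delta_{ij}(p_1d_i^*-d_ip_1)=0 .
\]
So $d_id_i^*=\lambda(g_i)$ with $g_i\in Q_t$, and $\tau(g_i)=\|d_i^*1\|^2=\|\hat S_i\|_2^2$. Finally, subtracting (b) from its adjoint and using (a) gives $\sum_i[Y_i,\hat S_i]=0$.
\end{proof}

\subsection{The cycle $\Omega$.}
For a skew-adjoint $h\in N$, let $S^h_i=S_i-[h,X_i]$.

\begin{lem}\label{cycle}
Let $M$ be diffuse. There is $\Omega\in L^2(N)^n$ such that
\[
\sum_i[X_i,\Omega_i]=0,\qquad \|\Omega\|_2^2=\langle S,\Omega\rangle=n-1 .
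\]
Furthermore, $\inf_h\|S^h\|_2^2=n-1$.
\end{lem}

\begin{proof}
Let $H=L^2(M\bt M^o)$, identified with the Hilbert--Schmidt operators on $L^2(M)$. Let $\Pi\in M_n(M\bt M^o)$ be the projection of $H^n$ onto the space of cycles $\{(T_i):\sum[X_i,T_i]=0\}$. The orthogonal complement of this space is the closure of the range of $T\mapsto([X_i,T])_i$. That map is injective, because a diffuse algebra commutes with no non-zero compact operator. So $\Pi$ has non-normalized trace $n-1$; this is the dimension count of \cite[\S3.1]{CS}.

The closed spans $K_j$ of $MS_jM$ are mutually orthogonal, and $aS_jb\mapsto a\otimes b^o$ identifies each with the bimodule $H$. The component of $S$ in $K_j^n\cong H^n$ is the $j$-th standard basis vector. Let $\Omega$ be obtained by applying $\Pi$ to each of these components. Then $\Omega$ is a cycle, and $\|\Omega\|_2^2=\langle S,\Omega\rangle=\Tr\Pi=n-1$.

By construction $S-\Omega$ is a limit of tuples $([h,X_i])_i$ with $h\in N$. Replacing $h$ by its skew-adjoint part replaces $S_i-[h,X_i]$ by its self-adjoint part, so the infimum is at most $n-1$. It is at least $n-1$, because $\langle S^h,\Omega\rangle=n-1$.
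\end{proof}

The last assertion of Lemma \ref{dual} gives $\sum_i\tau([h,Y_i]\hat S_i)=0$. So for fixed $h$,
\begin{equation}\label{inner}
\langle S^h,\hat S\rangle=\varphi(t)+O(\sqrt t).
\end{equation}
By Cauchy--Schwarz and Lemma \ref{cycle} we recover, for diffuse $M$, the estimate behind the known inequality $\delta^*\ge1$ \cite{Sh}:
\begin{equation}\label{upper}
\limsup_{t\to0}\varphi(t)\le n-1 .
\end{equation}

\subsection{Amenable algebras.}

\begin{thm}\label{amenable}
If $M$ is diffuse and amenable, then \eqref{goal} holds.
\end{thm}

\begin{proof}
Fix a skew-adjoint $h\in N$. Put $u=\exp(\sqrt t\,h)$, $Z_i=uX_iu^*$ and $P=uMu^*$. Then
\begin{equation}\label{YZ}
Y-Z=\sqrt t\,S^h+O(t).
\end{equation}
As $P$ is amenable, $a\otimes b^o\mapsto\tau(ab)$ is a state on $Q_t\otimes_{\min}P^o$. Extend it to a state on $B(L^2(Q_t))\otimes_{\min}P^o$, with GNS representation $\pi$ and cyclic vector $\zeta$. Let
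\[
D_i=\pi(d_i\otimes1),\qquad V_i=\pi(\lambda(Y_i)\otimes1-1\otimes Z_i^o).
\]
By Lemma \ref{dual}(b), $\sum_i[D_i,V_i]\ge\sqrt t\,(n-1)$. Each $V_i$ is self-adjoint, so
\[
\sqrt t\,(n-1)\le\sum_i\operatorname{Re}\big\langle V_i\zeta,\ 2D_i^*\zeta-(D_i+D_i^*)\zeta\big\rangle .
\]
Now $\|V_i\zeta\|=\|Y_i-Z_i\|_2$. By (c) and (a) of the same lemma,
\[
\|D_i^*\zeta\|=\|\hat S_i\|_2,\qquad
\langle V_i\zeta,(D_i+D_i^*)\zeta\rangle=\tau(\hat S_i(Y_i-Z_i)).
\]
Hence
\[
\sqrt t\,(n-1)\le2\varphi(t)^{1/2}\|Y-Z\|_2-\langle Y-Z,\hat S\rangle .
\]
Put $R=\|S^h\|_2$. By \eqref{YZ} and \eqref{inner} this becomes $n-1\le2R\varphi^{1/2}-\varphi+O(\sqrt t)$, that is,
\[
\big(\varphi(t)^{1/2}-R\big)^2\le R^2-(n-1)+O(\sqrt t).
\]
Let $t\to0$, and then let $R^2\to n-1$ by Lemma \ref{cycle}.
\end{proof}

\subsection{Algebras nearly contained in $Q_t$.}

\begin{prop}\label{near}
Let $M$ be diffuse, and let $\G$ be a group of unitaries generating $M$. Fix $t$ and put $\gamma=\sup_{u\in\G}\|u^\perp\|_2$. Then
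\[
\varphi(t)^{1/2}\ge\sqrt{n-1}-6\sqrt n\,\gamma .
\]
\end{prop}

\begin{proof}
We may assume $n\ge2$. Write $e=e_t$, and work in the $N$-bimodule $L^2(\langle N,e\rangle,\Tr)$ of the basic construction, where $\Tr(aeb)=\tau(ab)$. For $a,b\in N$,
\begin{equation}\label{basic}
\|ae\|=\|ea\|=\|a\|_2,\qquad \langle[a,e],[b,e]\rangle=2\langle a^\perp,b\rangle .
\end{equation}
Let $T$ be the vector of least norm in the closed convex hull of $\{ueu^*:u\in\G\}$. It commutes with $\G$, hence with $M$. By convexity and \eqref{basic}, $\|T-e\|\le\sqrt2\,\gamma$ and $\|[a,T]\|\le2\|a\|_2$ for $a\in N$.

Let $\omega\in N^n$ and $r=\sum_i[X_i,\omega_i]$. Since $[Y_i,e]=0$ and $[X_i,T]=0$,
\[
\sqrt t\sum_i\langle[S_i,e],[\omega_i,T]\rangle
=-\sum_i\langle e,[X_i,[\omega_i,T]]\rangle=-\langle e,[r,T]\rangle .
\]
Since $\|S_i\|=2$, we also have
\[
|\langle[S_i,e],[\omega_i,T-e]\rangle|\le\|[\omega_i^*,[S_i,e]]\|\,\|T-e\|\le8\sqrt2\,\gamma\|\omega_i\|_2 .
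\]
Together with \eqref{basic}, these give
\[
|\langle S-\hat S,\omega\rangle|\le4\sqrt{2n}\,\gamma\|\omega\|_2+t^{-1/2}\|r\|_2 .
\]
By continuity this holds for all $\omega\in L^2(N)^n$. For $\omega=\Omega$ the last term vanishes, and we obtain
\[
\varphi(t)^{1/2}\|\Omega\|_2\ge|\langle\hat S,\Omega\rangle|\ge\|\Omega\|_2^2-6\sqrt n\,\gamma\|\Omega\|_2 .\qedhere
\]
\end{proof}

\section{The inclusion $Q_t\subset N$.}

In this section $M$ is arbitrary.

\subsection{Side information.}
Let $S'=(S'_1,\dots,S'_n)$ be a standard free semicircular family, free from $N$. Put $N'=W^*(N,S')$ and, for $\kappa>0$,
\[
B_\kappa=W^*(Y(t),\,S'+\kappa X)\subset N' .
\]

\begin{defn}
A number $t>0$ is \emph{good} if $\|e_{B_\kappa}x-e_tx\|_2\to0$ as $\kappa\to0$, for every $x\in L^2(N)$.
\end{defn}

\begin{lem}\label{good}
All but countably many $t$ are good.
\end{lem}

\begin{proof}
Let $\beta(v)$, $v\ge0$, be an $n$-tuple of free Brownian motions, free from $M$. Put $Z(v)=vX+\beta(v)$ and $\mathcal F_u=W^*(Z(v):v\le u)$. The projections $e_{\mathcal F_u}$ form an increasing family on a separable Hilbert space. So they are strongly right-continuous in $u$ outside a countable set. Let $u$ be a point of right-continuity and $t=1/u$.

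We may take $S=\beta(u)/\sqrt u$ and $S'=(\beta(u+\kappa^2)-\beta(u))/\kappa$. This realizes $N$ in a way that does not depend on $\kappa$, and
\[
Y(t)=Z(u)/u,\qquad S'+\kappa X=\big(Z(u+\kappa^2)-Z(u)\big)/\kappa .
\]
Thus $Q_t\subset B_\kappa\subset\mathcal F_{u+\kappa^2}$. For $x\in L^2(N)\ominus L^2(Q_t)$ it follows that
\[
\limsup_{\kappa\to0}\|e_{B_\kappa}x\|_2\le\|e_{\mathcal F_u}x\|_2 .
\]
The algebra $\mathcal F_u$ is generated by $Q_t$ and the bridge
\[
Z(v)-\tfrac vuZ(u)=\beta(v)-\tfrac vu\beta(u),\qquad v\le u .
\]
The bridge is a semicircular family orthogonal to $\beta(u)$, so it is free from $N$. Therefore $e_{\mathcal F_u}x=e_tx=0$. On $L^2(Q_t)$ both $e_{B_\kappa}$ and $e_t$ are the identity, so $t$ is good.
\end{proof}

\begin{lem}\label{lift}
Let $\kappa>0$ and let $b$ be a polynomial in $X$ and $S$. There is a polynomial $a$ in $Y$ and $S'+\kappa X$ such that $E_N(a)=b$.
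\end{lem}

\begin{proof}
We may write $b$ as a polynomial in $Y$ and $X$. Let $w(Y,X)$ be a monomial with $d$ letters from $X$, and expand $w(Y,S'+\kappa X)$. One term is $\kappa^dw(Y,X)$, and every other term has fewer than $d$ letters from $X$. By Lemma \ref{wick}, the image of such a term under $E_N$ is a linear combination of monomials in $Y$ and $X$ with fewer than $d$ letters from $X$. The lemma follows by induction on $d$.
\end{proof}

\subsection{The complement of $L^2(Q_t)$.}

\begin{thm}\label{coarse}
If $t$ is good, the $Q_t,Q_t$-bimodule $L^2(N)\ominus L^2(Q_t)$ is coarse.
\end{thm}

\begin{proof}
Let $z$ be the projection onto the singular part of $L^2(N')\ominus L^2(Q_t)$. The bimodule $L^2(N')\ominus L^2(N)$ is coarse, so $z\le e_N-e_t$. Also $z$ preserves $L^2(B_\kappa)$, because this is a sub-bimodule containing $L^2(Q_t)$.

Let $b$ and $a$ be as in Lemma \ref{lift}. Then $zb=ze_Na=za\in L^2(B_\kappa)$. This holds for every $\kappa$, and $zb\in L^2(N)$. As $t$ is good,
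\[
zb=\lim_{\kappa\to0}e_{B_\kappa}zb=e_tzb=0 .
\]
Such $b$ are dense in $L^2(N)$, so $z=0$.
\end{proof}

\subsection{The singular part over an amenable algebra.}

\begin{thm}\label{singular}
Let $t$ be good and let $P\subset M$ be an amenable von Neumann subalgebra. Let $z$ be the projection onto the singular part of the $Q_t,P$-bimodule $L^2(N)$. Then
\[
z\,\lambda(b^\perp)\,z=0\qquad\text{for all }b\in N .
\]
\end{thm}

\begin{proof}
Since $L^2(N')\ominus L^2(N)$ is coarse, $z$ is also the projection onto the singular part of $L^2(N')$. Let $\pi$ be the representation of $N'\otimes_{\min}P^o$ on $L^2(N')$ by left and right multiplication. Let $\pi_0$ be the representation of $C=Q_t\otimes_{\min}P^o$ on $L^2(Q_t)\bt L^2(P)$.

The representation of $C$ on the range of $z$ is disjoint from $\pi_0$ and from the one on the range of $1-z$. So $z\oplus0\in(\pi\oplus\pi_0)(C)''$. By Kaplansky's theorem there is a net of self-adjoint contractions $F_\alpha\in C$ with $\pi(F_\alpha)\to z$ and $\pi_0(F_\alpha)\to0$ strongly.

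The elements $h_\alpha=(\tau\otimes\id)(F_\alpha^2)\in P^o$ satisfy $\tau(h_\alpha)\to0$. Let $q_\alpha$ be the spectral projection of $h_\alpha$ for $[0,\tau(h_\alpha)^{1/2}]$, so that $\tau(q_\alpha)\to1$. Put $G_\alpha=(1\otimes q_\alpha)F_\alpha\in C$. Then
\begin{equation}\label{thin}
\pi(G_\alpha)\to z\ \text{strongly},\qquad \|(\tau\otimes\id)(G_\alpha G_\alpha^*)\|\to0 .
\end{equation}

Let $\ell_i$ now denote the creation operators for $N\subset N'$, and let $m\in N$. The map $k\mapsto(\tau\otimes\id)(G_\alpha G_\alpha^*(k\otimes1))$ is positive on $N$, because $\tau$ is a trace. So in $B(L^2(N'))\otimes_{\min}P^o$ we have
\[
\|(\ell_i^*\lambda(m)\otimes1)G_\alpha\|^2
=\|(\tau\otimes\id)(G_\alpha G_\alpha^*(m^*m\otimes1))\|
\le\|m\|^2\,\|(\tau\otimes\id)(G_\alpha G_\alpha^*)\|,
\]
which tends to $0$.

Fix $\kappa$, and let $b$ and $a$ be as in Lemma \ref{lift}. By Lemma \ref{wick}, $\lambda(b-a)$ is a finite sum of operators that begin with some $\lambda(m)\ell_i$ or end with some $\ell_i^*\lambda(m)$. Therefore
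\[
\|G_\alpha^*((b-a)\otimes1)G_\alpha\|_{\min}\to0 .
\]
The map $E_{B_\kappa}\otimes\id$ is a contraction for the minimal norm and is $C$-bimodular. Since $a\in B_\kappa$, we have $b-E_{B_\kappa}(b)=(b-a)-E_{B_\kappa}(b-a)$, and so
\[
\|G_\alpha^*((b-E_{B_\kappa}(b))\otimes1)G_\alpha\|_{\min}\to0 .
\]
Applying $\pi$ and using \eqref{thin}, we get $z\lambda(b-E_{B_\kappa}(b))z=0$.

Now let $\kappa\to0$. The elements $E_{B_\kappa}(b)$ are bounded and tend to $E_t(b)$ in $\|\cdot\|_2$, hence strongly. This proves the theorem for polynomials $b$. The general case follows by normality.
\end{proof}

\section{Computation of $\delta^*$ and $\delta^\star$.}

From now on $M$ is a II$_1$ factor.

\begin{defn}
A set $\mathcal S$ of unitaries of $M$ is \emph{recoverable} if
\[
\sup_{u\in\mathcal S}\|u-E_t(u)\|_2\to0
\]
as $t\to0$ through good values.
\end{defn}

\begin{lem}\label{recover}
If $M$ is generated by a recoverable group of unitaries, then \eqref{goal} holds.
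\end{lem}

\begin{proof}
Proposition \ref{near} gives $\liminf\varphi(t)\ge n-1$ along good $t$. For arbitrary $t$, Lemma \ref{good} provides a good $t'\in(t,t+t^2)$. Monotonicity of $\varphi(t)/t$ gives $\varphi(t)\ge\varphi(t')/(1+t)$. Now use \eqref{upper}.
\end{proof}

\subsection{Spectral gap and mixing.}
We write $\Ad u=\lambda(u)\rho(u^*)$.

\begin{lem}\label{gap}
Let $\G\subset\mathcal U(M)$ be a group generating a non-amenable factor, and let $\gamma>0$. There are a finite set $F\subset\G$ and $\theta,t_0>0$ with the following property. Let $V_u$, $u\in F$, be unitaries on a Hilbert space $\mathcal H$, and let $\eta\in L^2(N)\bt\mathcal H$ satisfy
\begin{gather}
\|(\lambda(y)\otimes1)\eta\|\le\|y\|_2,\quad\|(\rho(y)\otimes1)\eta\|\le\|y\|_2\qquad(y\in N),\label{subtr}\\
\|(\Ad u\otimes V_u)\eta-\eta\|\le\theta\qquad(u\in F).\nonumber
\end{gather}
Then $\|((1-e_t)\otimes1)\eta\|\le\gamma$ for all good $t<t_0$.
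\end{lem}

\begin{proof}
Let $t$ be good, and let $\eta$ be as above for some $F$ and $\theta$. By Theorem \ref{coarse} there is an isometric $Q_t,Q_t$-bimodule map
\[
\iota:L^2(N)\ominus L^2(Q_t)\to L^2(Q_t)\bt L^2(Q_t)\bt\ell^2\subset L^2(N)\bt L^2(N)\bt\ell^2 .
\]
Put $\zeta=(\iota(1-e_t)\otimes1)\eta$. Let $N$ act on the left on the first copy of $L^2(N)$, and on the right on the second. For $y\in N$,
\[
\|\lambda(y)\zeta\|=\|\lambda(E_t(y^*y)^{1/2})\zeta\|\le\|y\|_2,
\]
and likewise $\|\rho(y)\zeta\|\le\|y\|_2$. Thus, for $u\in F$ and $y=E_t(u)$,
\begin{align*}
\|(\lambda(u)\otimes V_u)\zeta-\rho(u)\zeta\|
&\le2\|u^\perp\|_2+\|(\lambda(y)\otimes V_u)\eta-(\rho(y)\otimes1)\eta\|\\
&\le4\|u^\perp\|_2+\theta .
\end{align*}
Let $\psi(T)=\langle(T\otimes1)\zeta,\zeta\rangle$ for $T\in B(L^2(N))$ acting on the first copy. Then $\psi|_N\le\tau$. Since $\rho(u)$ and $V_u$ are unitaries acting on the other tensor factors,
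\[
\|\psi(\lambda(u)^*\cdot\lambda(u))-\psi\|\le8\|u^\perp\|_2+2\theta .
\]

Suppose the lemma fails. Let $F$ increase to $\G$ and $\theta,t\to0$, use \eqref{pointwise}, and pass to a weak$^*$ limit point. We obtain a positive functional $\psi$ on $B(L^2(N))$ that is invariant under conjugation by $\G$, with $\psi(1)\ge\gamma^2$ and $\psi|_N\le\tau$. The last bound, with Cauchy--Schwarz and Kaplansky's theorem, shows that $\psi$ is $\G''$-central. Its restriction to the factor $\G''$ is a multiple of $\tau$. So $\G''$ is amenable, a contradiction.
\end{proof}

Note that every unitary $\eta\in N$ satisfies \eqref{subtr}, with $\mathcal H=\mathbb C$.

\begin{lem}\label{mixing}
Let $t$ be good, and let $b,w_k,w_k'$ be unitaries of $M$ such that $w_k\to0$ weakly and $\|w_kb-bw_k'\|_2\to0$. If $\|w_k^\perp\|_2\le\gamma$ and $\|w_k'^\perp\|_2\le\gamma$ for large $k$, then $\|b^\perp\|_2\le4\gamma$.
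\end{lem}

\begin{proof}
Let $y_k=E_t(w_k)$ and $y_k'=E_t(w_k')$. Then $\|y_kb-by_k'\|_2\le2\gamma+o(1)$. Applying $1-e_t$ gives
\[
\|y_kb^\perp-b^\perp y_k'\|_2\le2\gamma+o(1).
\]
The contractions $y_k$ tend weakly to $0$. Hence $\langle y_k\zeta,\zeta y_k'\rangle\to0$ for every vector $\zeta$ of a coarse bimodule, as one checks on elementary tensors. By Theorem \ref{coarse} this applies to $\zeta=b^\perp$, so $\|y_kb^\perp\|_2\le2\gamma+o(1)$. As $\|b^\perp\|\le2$,
\[
\|b^\perp\|_2=\|w_kb^\perp\|_2\le4\gamma+o(1).\qedhere
\]
\end{proof}

\begin{cor}\label{normalizer}
If $P\subset M$ is diffuse and $\mathcal U(P)$ is recoverable, then $\mathcal N_M(P)$ is recoverable.
\end{cor}

\begin{proof}
Take unitaries $w_k\in P$ tending weakly to $0$. For $b\in\mathcal N_M(P)$ apply Lemma \ref{mixing} with $w_k'=b^*w_kb$.
\end{proof}

\subsection{Regular amenable subalgebras.}

\begin{prop}\label{cartan}
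Let $M$ be non-amenable, and let $P\subset M$ be diffuse, amenable and regular. Then $\G=\mathcal N_M(P)$ is recoverable.
\end{prop}

\begin{proof}
For good $t$, let $z_t$ be the projection of Theorem \ref{singular}, and put $\nu_t=(1-z_t)1$. The projection $z_t$ commutes with $\lambda(Q_t)$. For $u\in\G$, the unitary $\rho(u)$ commutes with $\lambda(Q_t)$ and normalizes $\rho(P)$. It therefore carries coarse sub-bimodules to coarse sub-bimodules, and so commutes with $z_t$. Hence $z_t$ commutes with $\rho(M)$, and
\begin{equation}\label{nu}
(1-z_t)y=y\nu_t\quad(y\in Q_t),\qquad(1-z_t)x=\nu_tx\quad(x\in M).
\end{equation}

\emph{Case 1: $\|\nu_t\|\to0$ as $t\to0$ through good values.} Let $u\in\G$. By Theorem \ref{singular}, $z_t\lambda(u^\perp)z_t1=0$. With \eqref{nu} this gives
\[
u^\perp=z_t\lambda(u^\perp)\nu_t+\nu_tu-E_t(u)\nu_t .
\]
Thus $\|u^\perp\|_2\le4\|\nu_t\|$, and $\G$ is recoverable.

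\emph{Case 2: there are good $s_k\to0$ with $\|\nu_{s_k}\|^2\to c>0$.} We first show that the action of $\G$ on $P$ is weakly compact in the sense of \cite{OP}. Write $s=s_k$, and consider the vector $\hat\nu_k=1\otimes\nu_s$ in the $N,M$-bimodule
\[
L^2(N)\otimes_{Q_s}(1-z_s)L^2(N).
\]
By \eqref{nu}, $\|y\hat\nu_k\|=\|E_s(y^*y)^{1/2}\nu_s\|\le\|y\|_2$ for $y\in N$. By \eqref{nu} again and \eqref{pointwise},
\begin{equation}\label{central}
\|u\hat\nu_k-\hat\nu_ku\|\le2\|u-E_s(u)\|_2\to0,\qquad u\in\G .
\end{equation}

Since $P$ is amenable, this bimodule carries a representation of $P\otimes_{\min}P^o$. Let $\mu_k$ be the positive functional defined by $\hat\nu_k$:
\[
\mu_k(a\otimes b^o)=\langle a\hat\nu_kb,\hat\nu_k\rangle=\langle E_s(a)\nu_sb,\nu_s\rangle .
\]
The $Q_s,P$-bimodule $(1-z_s)L^2(N)$ is coarse, so $\mu_k$ extends to a normal functional on $P\bt P^o$. Let $\eta_k$ be the positive square root of its density, viewed as a vector of $L^2(N)\bt L^2(P^o)$. It satisfies \eqref{subtr}, because $\mu_k(a\otimes1)\le\tau(a)$ for $a\ge0$.

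For $u\in\G$ let $\sigma_u$ be the automorphism of $P$ and of $P^o$ given by conjugation by $u$, and let $V_u$ be the unitary it induces on $L^2(P^o)$. By \eqref{central}, $\|\mu_k\circ(\sigma_u\otimes\sigma_u)-\mu_k\|\to0$. The Powers--St\o rmer inequality gives
\begin{equation}\label{wc1}
\|(\Ad u\otimes V_u)\eta_k-\eta_k\|\to0,\qquad u\in\G .
\end{equation}
Also by \eqref{central},
\begin{equation}\label{wc2}
\|(a\otimes a^{*o})\eta_k-\eta_k\|=\|a\hat\nu_ka^*-\hat\nu_k\|\to0,\qquad a\in\mathcal U(P).
\end{equation}
Any weak$^*$ limit point of the functionals $x\mapsto\mu_k(E_P(x)\otimes1)$ on $M$ is dominated by $\tau$ and is $\G$-invariant. Since $\G$ generates the factor $M$, it equals $c\tau$. As $E_P=E_PE_M$ on $N$, we conclude that
\begin{equation}\label{wc3}
\|(\lambda(y)\otimes1)\eta_k\|^2\to c\|y\|_2^2,\qquad y\in N .
\end{equation}

Now fix $\gamma>0$, take $t_0$ from Lemma \ref{gap}, and fix a good $t<t_0$. By \eqref{wc1}, for large $k$ the vector $\eta_k'=(e_t\otimes1)\eta_k$ is within $\gamma$ of $\eta_k$. Let $a\in\mathcal U(P)$. Applying $(1-e_t)\otimes1$ to \eqref{wc2} gives
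\[
\|((1-e_t)\lambda(a)\otimes1)\eta_k\|\le\gamma+o(1).
\]
Since $(1-e_t)\lambda(a)e_t=\lambda(a^\perp)e_t$, we get $\|(\lambda(a^\perp)\otimes1)\eta_k'\|\le2\gamma+o(1)$. Hence $\|(\lambda(a^\perp)\otimes1)\eta_k\|\le4\gamma+o(1)$. By \eqref{wc3}, $\|a^\perp\|_2\le4\gamma/\sqrt c$.

This bound does not depend on $a$, so $\mathcal U(P)$ is recoverable. Corollary \ref{normalizer} finishes the proof.
\end{proof}

\subsection{The equality $\delta^*=\delta^\star=1$.}
Recall from \cite{Po1} that $P\subset M$ has the \emph{relative property $T$} if for each $\gamma>0$ there are a finite set $F\subset M$ and $\theta>0$ with the following property. Whenever a vector $\zeta$ of an $M$-bimodule induces $\tau$ on both sides and $\|[x,\zeta]\|\le\theta$ for $x\in F$, there is a $P$-central vector within $\gamma$ of $\zeta$. For $P=M$ this is property $T$.

\begin{thm}\label{main}
Let $X_1,\dots,X_n$ be self-adjoint generators of a II$_1$ factor $M$. Assume one of the following:

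(a) $M$ has a diffuse regular amenable subalgebra;

(b) $M$ has property $\Gamma$;

(c) $M$ is the tensor product of two II$_1$ factors;

(d) $M$ has a diffuse regular subalgebra with the relative property $T$.

\noindent Then $t\,\Phi^*(X+\sqrt t\,S)\to n-1$ as $t\to0$, and $\delta^*(X)=\delta^\star(X)=1$.
\end{thm}

\begin{proof}
By Theorem \ref{amenable} we may assume that $M$ is non-amenable. By Lemma \ref{recover} it is then enough to find a recoverable group generating $M$.

(a) This is Proposition \ref{cartan}.

(b) Let $w_k$ be a central sequence of unitaries of trace $0$. As $M$ is a factor, $w_k\to0$ weakly. Given $\gamma>0$, apply Lemma \ref{gap} with $\G=\mathcal U(M)$ and $\eta=w_k$. For good $t<t_0$ and large $k$ we get $\|w_k^\perp\|_2\le\gamma$. Lemma \ref{mixing}, with $w_k'=w_k$, gives $\|b^\perp\|_2\le4\gamma$ for all $b\in\mathcal U(M)$. So $\mathcal U(M)$ is recoverable.

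(c) Let $M=M_1\bt M_2$. We may assume that $M_2$ is non-amenable. Lemma \ref{gap}, with $\G=\mathcal U(M_2)$ and $\eta\in\mathcal U(M_1)$, shows that $\mathcal U(M_1)$ is recoverable. Since $M_1$ is diffuse and regular, Corollary \ref{normalizer} applies.

(d) Let $P$ be the subalgebra. The vector $e_t\in L^2(\langle N,e_t\rangle,\Tr)$ induces $\tau$ on both sides. By \eqref{basic}, $\|[x,e_t]\|=\sqrt2\,\|x^\perp\|_2$, which tends to $0$ for each $x\in M$ by \eqref{pointwise}. The relative property $T$ makes this convergence uniform on $\mathcal U(P)$. Now apply Corollary \ref{normalizer}.
\end{proof}

\subsection{Some consequences for free entropy.}

\begin{cor}
Let $n\ge2$ and assume that $\chi^*(X_1,\dots,X_n)>-\infty$. Then $W^*(X_1,\dots,X_n)$ is a prime II$_1$ factor. It has no Cartan subalgebra, and more generally no diffuse regular amenable subalgebra. It has neither property $\Gamma$ nor property $T$. In particular, all of this holds when $\Phi^*(X_1,\dots,X_n)<\infty$.
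\end{cor}

\begin{proof}
The algebra is a factor by \cite{Da}. By subadditivity of $\chi^*$ \cite{V5}, $\chi^*(X_1)>-\infty$. So $X_1$ has no atoms and the factor is of type II$_1$. Under any hypothesis of Theorem \ref{main} we would have \eqref{goal}, and hence $\chi^*(X)=-\infty$.

For the last assertion, $\varphi(t)/t\le\Phi^*(X)$ by \cite{V5}. So finite Fisher information implies finite entropy.
\end{proof}

\section{Appendix: Creation operators.}

We collect the standard facts on free products used above (compare \cite[Appendix II]{CS}). Let $(P,\tau)$ be a tracial von Neumann algebra, and let $S_1,\dots,S_n$ be a standard free semicircular family, free from $P$. Then
\[
L^2(W^*(P,S))=\bigoplus_{k\ge0}\ \bigoplus_{i_1,\dots,i_k}L^2(P)^{\bar\otimes(k+1)},
\]
with $P$ acting on the outer tensor factors. In particular the complement of $L^2(P)$ is a coarse bimodule over $P$, and hence over any pair of its subalgebras.

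Write elementary tensors as $m_0\otimes_{i_1}m_1\otimes_{i_2}\cdots\otimes_{i_k}m_k$. Define isometries by $\ell_iv=1\otimes_iv$ and $r_iv=v\otimes_i1$. Then $\lambda(S_i)=\ell_i+\ell_i^*$ and $\rho(S_i)=r_i+r_i^*$. The adjoint $\ell_i^*$ vanishes on $L^2(P)$, and $\ell_i^*(m\otimes_jv)=\delta_{ij}\tau(m)v$. It follows that, for $m\in P$,
\[
\ell_i^*\lambda(m)\ell_j=\delta_{ij}\tau(m),\qquad[\ell_i^*,\rho(m)]=0,\qquad[\ell_i^*,\rho(S_j)]=\delta_{ij}p_1 .
\]

\begin{lem}\label{wick}
Let $a=m_0S_{i_1}m_1\cdots S_{i_k}m_k$ with $m_j\in P$. Then $E_P(a)$ is a linear combination of products of some of the $m_j$. Moreover $\lambda(a-E_P(a))$ is a finite sum of operators of the form $\lambda(m)\ell_iT$ or $T\ell_i^*\lambda(m)$, with $m\in P$ and $T$ bounded.
\end{lem}

\begin{proof}
Substitute $\ell_i+\ell_i^*$ for $\lambda(S_i)$, expand, and apply $\ell_i^*\lambda(m)\ell_j=\delta_{ij}\tau(m)$ as long as possible. In each remaining word all creation operators stand to the left of all annihilation operators. A word that contains an operator of either kind has one of the two stated forms, and its compression to $L^2(P)$ is zero. The other words are scalar multiples of products of some of the $m_j$. Compressing to $L^2(P)$ shows that their sum is $E_P(a)$.
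\end{proof}

\end{document}
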